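\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Uu}{U}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\MSL}{MSL}
\DeclareMathOperator{\MSO}{MSO}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Uni}{\mathcal{U}}
\newcommand{\Ah}{\widehat{A}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
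\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheoremstyle{par}{}{}{}{}{}{.}{ }{}
\theoremstyle{par}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\rref}[1]{(\ref{#1})}

\begin{document}
\begin{abstract}
We determine the closed oriented manifolds which occur as real loci of smooth projective real varieties equipped with a square root of the canonical bundle. They are exactly those whose twisted $\Ah$-numbers are integers. Thus the oriented version of the Nash--Tognoli theorem holds for all spin manifolds, and in all dimensions not divisible by four, while it holds for a four-manifold if and only if its signature is divisible by eight.
\end{abstract}

\title{A Nash--Tognoli theorem for algebraic orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
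Answering a question of Nash \cite{Nash}, Tognoli \cite{Tognoli} proved that every closed smooth manifold is diffeomorphic to the real locus of a smooth projective real variety. The corresponding statement up to unoriented cobordism is due to Milnor \cite{Milnor}, and is one of the ingredients of the proof.

Orientations also have an algebraic counterpart. An \emph{orientation} of a smooth variety $X$ is a line bundle $L$ together with an isomorphism
\[
\rho \colon L^{\otimes 2} \xrightarrow{\sim} \omega_X.
\]
Over the real numbers it induces an orientation of the manifold $X(\Rr)$. This structure is what allows one to integrate over $X$ with values in the Witt ring of the base field, and its relative form is the standard hypothesis of quadratic enumerative geometry \cite{KW,Levine}. The oriented version of Nash's problem is then:
\begin{itemize}
\item[---] which closed oriented manifolds are real loci of oriented smooth projective varieties?
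\end{itemize}

The closest earlier results concern the associated cobordism theories. Levine--Yang--Zhao \cite{LYZ} studied the special linear cobordism spectrum $\MSL$ away from the prime two, and Bachmann--Hopkins \cite{BH} proved that its $\eta$-periodic coefficient ring is polynomial over the Witt ring. Bannwart \cite{Bannwart} identified the real realisation of $\MSL$ with $\MSO$, and the variant attached to square roots of determinants is studied by Nandy--Zolotarev \cite{NZ}. But as far as we know the above question has not been answered, even up to cobordism.\\

In this paper we give a complete answer. Let $M$ be a closed oriented manifold. We say that $M$ is \emph{integral} if the rational number
\[
\int_M \Ah(M) \operatorname{ch}(\xi)
\]
is an integer whenever $\xi$ is a polynomial with integer coefficients in the exterior powers of $TM \otimes \Cc$. Our main result is the following (see \rref{th:main}):

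\begin{thm}
\label{intro:main}
Let $M$ be a closed oriented manifold of positive dimension. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item there exist an oriented smooth projective real variety $X$ and an orientation-preserving diffeomorphism $M \simeq X(\Rr)$,
\item the manifold $M$ is integral.
\end{enumerate}
When they hold, the variety $X$ may be chosen geometrically connected.
\end{thm}

These are the conditions that the index theorem imposes on spin manifolds, although the manifolds $X(\Rr)$ need not be spin. Here are some concrete consequences (see \rref{p:cor}):

\begin{cor}
\label{intro:cor}
Let $M$ be a closed oriented manifold of dimension $d \geq 1$. Say that $M$ is \emph{realisable} if it satisfies the first condition of Theorem~\ref{intro:main}.
\begin{enumerate}[(i)]
\item If $d$ is not divisible by $4$, or if $M$ is spin, then $M$ is realisable.
\item If $d=4$, then $M$ is realisable if and only if its signature is divisible by $8$.
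\item If $d \equiv 4 \pmod 8$ and $M$ is realisable, then its signature is divisible by $8$.
\item The manifolds $\Cc\Pp^{2n}$ for $n \geq 1$ are not realisable.
\end{enumerate}
\end{cor}

The proof has three parts. In \S\ref{sect:integrality} we obtain the integrality conditions by applying the Lefschetz formula of Atiyah--Segal--Singer to the action of the complex conjugation on twisted harmonic spinors of $X(\Cc)$.

In \S\ref{sect:cobordism} we realise every integral cobordism class modulo torsion. We follow the method that Stong \cite{Stong-II} devised for spin manifolds, which consists in exhibiting generators whose characteristic numbers are independent modulo each prime. Our generators are Grassmannians of $2$-planes, and Hilbert squares of varieties without real points.

In \S\ref{sect:models} we pass from cobordism classes to diffeomorphism classes (see \rref{th:cobordism_invariance}):

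\begin{thm}
\label{intro:invariance}
Let $M$ be a closed oriented manifold and $Z$ an oriented smooth projective real variety, both of dimension $d \geq 1$. If $2[M]=2[Z(\Rr)]$ in the oriented cobordism group, then $M$ is realisable.
\end{thm}

Tognoli's argument does not give this statement. It produces a variety with real locus $M \sqcup Z(\Rr)$ having $Z$ as a component, and then discards that component. But the two components meet along a divisor without real points, which contributes to the canonical bundle of the remaining one, and in general destroys its square root. We construct instead a variety $Y$ of dimension $d+1$ containing $Z$ as a divisor, such that $M \sqcup Z(\Rr)$ is dual to the first Stiefel--Whitney class of $Y(\Rr)$. After a blow-up without real points the divisor $Z$ can be contracted, and $X$ is obtained as a hypersurface which does not meet $Z$ at all. When $Z$ is empty, this is an algebraic version of Wall's boundary operator \cite{Wall}. The contraction of subvarieties to points is a technique familiar from the work of Akbulut--King \cite{AK}.\\

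Besides the index theorem and resolution of singularities, the external results used in the proof of Theorem~\ref{intro:main} are the facts on oriented cobordism listed in \rref{p:Omega}, and the relative Tognoli theorem stated in \rref{p:AK}.

\section{Notation and basic facts}

\begin{para}
Manifolds are smooth. A \emph{variety} is a smooth projective equidimensional $\Rr$-scheme, not necessarily connected. A line bundle $F$ on a variety $X$ induces a real line bundle $F(\Rr)$ on the manifold $X(\Rr)$. We write $F^k$ for $F^{\otimes k}$.
\end{para}

\begin{para}
\label{p:Lambda}
Let $(L,\rho)$ be an orientation of a variety $X$. We orient $X(\Rr)$ by declaring the forms $\rho(l \otimes l)$ positive, for all nonzero $l \in L(\Rr)$. This construction is compatible with disjoint unions and products, and replacing $\rho$ with $-\rho$ reverses the orientation. Therefore the classes $[X(\Rr)]$, where $X$ runs over the oriented varieties, are the homogeneous elements of a graded subring
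\[
\Lambda \subset \Omega
\]
of the oriented cobordism ring $\Omega$.
\end{para}

\begin{para}
\label{p:numbers}
Let $M$ be a closed oriented manifold of dimension $4n$, and let $\pm x_1,\dots,\pm x_{2n}$ be the Chern roots of $TM \otimes \Cc$. Set $\gamma_j=e^{x_j}+e^{-x_j}-2$. For a symmetric polynomial $f$ with integer coefficients in $2n$ variables, we write
\[
\Ah_f(M) = \int_M f(\gamma_1,\dots,\gamma_{2n}) \prod_j \frac{x_j}{e^{x_j/2}-e^{-x_j/2}} \in \Qq.
\]
The ring of such polynomials $f$ is generated by the coefficients of the powers of $t$ in
\begin{equation}
\label{eq:lambda}
\prod_j \big((1+t)^2+t\gamma_j\big) = \prod_j (1+te^{x_j})(1+te^{-x_j}),
\end{equation}
which are the Chern characters of the exterior powers of $TM \otimes \Cc$. Thus $M$ is integral if and only if all the numbers $\Ah_f(M)$ are integers. Manifolds of dimension not divisible by four are always integral.
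\end{para}

\begin{para}
\label{p:kappa}
Let $B(t)=1+b_1t+b_2t^2+\cdots$, where $b_i$ is a variable of weight $i$. In the notation of \rref{p:numbers}, we set
\[
\kappa(M) = \int_M \prod_j B(\gamma_j)\frac{x_j}{e^{x_j/2}-e^{-x_j/2}}, \qquad h(M) = \int_M \prod_j B(x_j^2).
\]
This defines a ring morphism $\kappa \colon \Omega \to \Qq[b_1,b_2,\dots]$, and $M$ is integral if and only if $\kappa(M)$ has integer coefficients. The polynomial $\kappa(M)$ has weight at most $n$, and its component of weight $n$ is $h(M)$. The coefficient of $b_n$ in $h(M)$ is the Pontryagin number $s_n(M)=\int_M \sum_j x_j^{2n}$.
\end{para}

\begin{para}
\label{p:Omega}
We will use the following results of Thom, Milnor, Novikov, Wall and Conner--Floyd (see \cite{Wall}, \cite[Chapter~IX]{Stong-Notes} and \cite[\S14]{CF}).
\begin{enumerate}[(i)]
\item The groups $\Omega_d$ are finitely generated, and their torsion is killed by $2$. The group $\Omega_d$ is finite unless $d=4n$, in which case its rank is the number of partitions of $n$.
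\item Let $p$ be an odd prime, and $z_n \in \Omega_{4n}$ for $n \geq 1$. Assume that the $p$-adic valuation of $s_n(z_n)$ is $1$ when $2n+1$ is a power of $p$, and $0$ otherwise. Then the elements $z_n$ generate the $\Zz_{(p)}$-algebra $\Omega \otimes \Zz_{(p)}$.
\item The reduced oriented bordism groups of $\Rr\Pp^\infty$ are direct sums of groups $\widetilde{H}_i(\Rr\Pp^\infty;\Omega_j)$, and in particular are killed by $2$.
\end{enumerate}
\end{para}

\begin{para}
\label{p:Weierstrass}
Let $U$ be a smooth affine $\Rr$-scheme such that $U(\Rr)$ is compact, and $F$ a line bundle on $U$. Then $F$ is generated by finitely many sections, so that by the Weierstrass theorem $H^0(U,F)$ is $C^1$-dense in the space of smooth sections of $F(\Rr)$.

Now let $X$ be a variety, $A$ a very ample line bundle, and $q \in H^0(X,A^2)$ the sum of the squares of a basis of $H^0(X,A)$. The affine scheme $\{q \neq 0\}$ contains $X(\Rr)$. Thus for any line bundle $F$ on $X$, every smooth section of $F(\Rr)$ is a $C^1$-limit of sections $s/q^k$, where $s \in H^0(X,F \otimes A^{2k})$.
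\end{para}

\begin{para}
\label{p:induced}
Let $N$ be a closed manifold, and $u$ a section of $\det T^*N$ transverse to the zero-section, with zero-locus $M$. If $t$ is a local equation of $M$, we may write locally
\[
u = t\, dt \wedge \alpha.
\]
The form $\alpha|_M$ does not vanish, and its sign is independent of the choice of $t$. It thus defines an orientation of $M$, which we call \emph{induced by $u$}. Since the square of a real line bundle $\lambda$ is canonically oriented, the same applies to sections of $\det T^*N \otimes \lambda^2$. If $u'$ is sufficiently $C^1$-close to $u$, the zero-loci of $u$ and $u'$ are diffeomorphic as oriented manifolds.
\end{para}

\section{The integrality conditions}
\label{sect:integrality}

In this section $X$ is a variety of dimension $d=4n \geq 4$, with an orientation $(L,\rho)$. We write $M=X(\Rr)$, and denote by $\sigma$ the complex conjugation of $X(\Cc)$.

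\begin{para}
\label{p:Gamma}
The preimage of $\Uu(d) \subset \SO(2d)$ in $\Spin(2d)$ is the connected group
\[
G=\{(g,z) \in \Uu(d) \times \Uu(1) \mid \det g=z^2\}.
\]
Let $c \in \Spin(2d)$ be the product of the elements of an orthonormal basis of $i\Rr^d \subset \Cc^d$. It lifts the complex conjugation of $\Cc^d$, and $c^2=1$ because $d$ is divisible by $4$. As $G$ is connected, the conjugation by $c$ is the automorphism $(g,z) \mapsto (\bar g,\bar z)$ of $G$. We denote by $\Gamma \subset \Spin(2d)$ the subgroup generated by $G$ and $c$.
\end{para}

\begin{para}
\label{p:P}
Choose a $\sigma$-invariant K\"ahler metric on $X(\Cc)$. Let $P$ be the space of pairs consisting of a unitary frame $(v_1,\dots,v_d)$ at a point of $X(\Cc)$, and an element $l$ of the fibre of $L^\vee$ such that $\rho^\vee(v_1 \wedge \dots \wedge v_d)=l \otimes l$. This is a principal $G$-bundle over $X(\Cc)$. Since $L$ and $\rho$ are defined over $\Rr$, the involution $\sigma$ lifts to $P$, with $\sigma(pg)=\sigma(p)\bar g$. For every $\Gamma$-module $R$, the bundle $P \times_G R$ is thus $\sigma$-equivariant, through $[p,r] \mapsto [\sigma(p),cr]$. In the same way $P \times_G \Spin(2d)$ is a spin structure on $X(\Cc)$, to which $\sigma$ lifts as an involution.

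The fixed locus $P^\sigma$ consists of the pairs for which the frame and $l$ are both real. It is a principal $(\SO(d) \times \{\pm 1\})$-bundle over $M$, and the frames which occur are exactly the orthonormal frames of $M$ which are positive for the orientation of \rref{p:Lambda}.
\end{para}

\begin{proposition}
\label{prop:integral}
The real locus of an oriented variety is integral.
\end{proposition}
\begin{proof}
Only the dimensions $d=4n \geq 4$ require an argument. Let $R$ be a virtual complex representation of $\Gamma$, and $\tau(R)$ the trace of $\sigma$ on the index of the Dirac operator of $X(\Cc)$ twisted by $P \times_G R$. As $\sigma$ is an involution, we have $\tau(R) \in \Zz$.

We compute $\tau(R)$ with the Lefschetz formula \cite[(3.9) and (2.17)]{AS}. All the bundles involved are associated over $M$ with $P^\sigma$, and the factor $\{\pm 1\}$ is invisible in rational cohomology. So the integrand is a characteristic class of the \emph{oriented} bundle $TM$, obtained by evaluating characters at $ct$, where $t$ lies in the maximal torus $\SO(2)^{2n}$ of $\SO(d)$. In particular the signs below are the same for all connected components of $M$.

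The element $ct$ acts on $\Rr^d \otimes \Cc$ with eigenvalues $e^{\pm x_j}$, and on $i\Rr^d \otimes \Cc$ with eigenvalues $-e^{\pm x_j}$. Write $a_j=e^{x_j/2}-e^{-x_j/2}$ and $a_j'=e^{x_j/2}+e^{-x_j/2}$. Up to sign, the difference of the half-spin characters is $\prod a_ja_j'$, the class $\lambda_{-1}$ of the complexified normal bundle contributes $\prod a_j'^2$, the Todd class of $TM \otimes \Cc$ is $\prod x_j^2/a_j^2$, and the Euler class of $TM$ is $\prod x_j$. Denoting by $\chi_R$ the character of $R$ at $ct$, we obtain
\[
\tau(R) = \pm \int_M \chi_R \prod_j \frac{x_j}{a_ja_j'} = \pm 2^{-2n} \int_M \chi_R \prod_j \frac{2x_j}{e^{x_j}-e^{-x_j}}.
\]

The characters of the exterior powers of $\Rr^{2d} \otimes \Cc$ are the coefficients of the powers of $T$ in $\prod_j (1-T^2e^{2x_j})(1-T^2e^{-2x_j})$. In view of \eqref{eq:lambda}, for each $f$ as in \rref{p:numbers} we may thus choose $R$ so that $\chi_R$ is obtained from $f(\gamma_1,\dots,\gamma_{2n})$ by the substitution $x_j \mapsto 2x_j$. The last integrand above is then obtained from that of $\Ah_f(M)$ by the same substitution, which multiplies the top degree component by $2^{2n}$. Therefore $\Ah_f(M)=\pm\tau(R) \in \Zz$.
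\end{proof}

\section{Cobordism classes}
\label{sect:cobordism}
\numberwithin{theorem}{subsection}

\subsection{Hilbert squares and Grassmannians}

\begin{lemma}
\label{lemm:Hilb}
Let $Y$ be a connected oriented variety of even dimension $m \geq 2$ such that $Y(\Rr)=\varnothing$. Then the quotient of $Y(\Cc)$ by the complex conjugation is a connected orientable manifold, whose class (for either orientation) belongs to $\Lambda$.
\end{lemma}
\begin{proof}
Let $\widetilde{Y}$ be the blow-up of the diagonal in $Y \times Y$, and $D$ its exceptional divisor. The quotient $\pi \colon \widetilde{Y} \to X$ by the exchange of factors is the Hilbert scheme of subschemes of length two in $Y$, and is a variety. As $Y$ has no real point, the real points of $X$ are the pairs of conjugate points of $Y(\Cc)$. So $X(\Rr)$ is the quotient of the statement. It is connected since $Y$ is, hence it will suffice to prove that $\omega_X$ is a square.

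We have equivariant isomorphisms
\[
\pi^*\omega_X \simeq \omega_{\widetilde{Y}}(-D) \simeq (\omega_Y \boxtimes \omega_Y)((m-2)D),
\]
where the involution acts on $\omega_Y \boxtimes \omega_Y$ by exchanging the factors without sign, because $m$ is even. If $L^2 \simeq \omega_Y$, this is the square of the equivariant line bundle $(L \boxtimes L)((m/2-1)D)$. Along the fixed locus $D$, the involution acts on the latter by $(-1)^{m/2-1}$. Multiplying the linearisation by this sign does not affect the square, and yields a line bundle which descends to $X$.
\end{proof}

\begin{para}
\label{p:hypersurface}
Let $Y$ be a smooth complex hypersurface of multidegree $(d_1,\dots,d_k)$ in $\Pp^{a_1} \times \dots \times \Pp^{a_k}$, where $a_1+\dots+a_k=2n+1$ and $a_i<2n$ for all $i$. The $2n$-th power of each hyperplane class vanishes, so that only the normal bundle contributes to $s_n$, and
\begin{equation}
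\label{eq:s_n}
s_n(Y) = -\frac{(2n+1)!}{a_1!\cdots a_k!}\, d_1^{a_1}\cdots d_k^{a_k}.
\end{equation}
\end{para}

\begin{lemma}
\label{lemm:y}
There exist elements $y_n \in \Lambda \cap \Omega_{4n}$ for $n \geq 1$ such that:
\begin{enumerate}[(i)]
\item $\kappa(y_1)=1-24b_1$,
\item if $n$ is not a power of two, then $s_n(y_n)$ is odd,
\item if $n=2k$ is a power of two, then $h(y_n)-b_k^2$ is congruent modulo $2$ to a polynomial in $b_1,\dots,b_{k-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Case $n=1$:} We apply \rref{lemm:Hilb} to the quartic surface $t_0^4+t_1^4+t_2^4+t_3^4=0$. A K3 surface has $\Ah$-genus $2$ and $s_1=-48$, and these numbers are halved in the quotient. (Such quotients are familiar from \cite{Hitchin}.)\\

\emph{Case $n$ not a power of two:} Let $a$ be the largest power of two dividing $2n$, and $b=2n-a$. Both are even and positive, and $\binom{2n}{a}$ is odd. Let $C$ be the conic without real points, and $Y \subset \Pp^a \times \Pp^b \times C$ a smooth member of the linear system of $\Oc(1) \boxtimes \Oc(1) \boxtimes \omega_C^{-1}$. Then $\omega_Y$ is the restriction of $\Oc(-a) \boxtimes \Oc(-b) \boxtimes \Oc$, which is a square. By \rref{lemm:Hilb} and \eqref{eq:s_n}, we obtain $y_n \in \Lambda$ such that
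\[
s_n(y_n) = (2n+1)\binom{2n}{a}.
\]

\emph{Case $n=2k$ a power of two:} Let $X=\Gr(2,2n+2)$, with universal rank two bundle $\Uni$. Then $\omega_X \simeq (\det \Uni)^{2n+2}$ is a square, and we set $y_n=[X(\Rr)]$. The double cover of $X(\Rr)$ parametrising oriented planes is a complex quadric of dimension $2n$, on which the Euler class $x$ of $\Uni$ satisfies $\int x^{2n}=2$. Since
\[
TX(\Rr) \oplus (\Uni \otimes \Uni) \simeq \Uni^{\oplus (2n+2)},
\]
the polynomial $\pm h(y_n)$ is the coefficient of $t^n$ in $B(t)^{2n+2}/B(4t)$. Modulo $2$, this is the square of the coefficient of $t^k$ in $B(t)^{2k+1}$, and the statement follows.
\end{proof}

\subsection{The ring \texorpdfstring{$\Lambda$}{Lambda} modulo torsion}

\begin{lemma}
\label{lemm:odd}
For every odd prime $p$, we have $\Lambda \otimes \Zz_{(p)} = \Omega \otimes \Zz_{(p)}$.
\end{lemma}
\begin{proof}
We find elements $z_n \in \Lambda$ as in (\ref{p:Omega}.ii). We take $z_1=y_1$. Let $n \geq 2$ and $2 \leq i \leq 2n-1$. Write $\{i,2n+1-i\}=\{a,b\}$ with $a$ even and $b$ odd, and let $Y$ be a smooth complex hypersurface of bidegree $(1,2)$ in $\Pp^a \times \Pp^b$. Its canonical bundle $\Oc(-a,1-b)$ is a square. We apply \rref{lemm:Hilb} to $Y$ viewed as an $\Rr$-scheme, whose complex points form two copies of $Y$ exchanged by the conjugation. This gives $[Y] \in \Lambda$, and $s_n(Y)=-2^b\binom{2n+1}{i}$ by \eqref{eq:s_n}.

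If $2n+1 \leq p$ we take $i=2$. Otherwise we let $i$ be the largest power of $p$ which is strictly smaller than $2n+1$. In both cases $\binom{2n+1}{i}$ has the required valuation.
\end{proof}

\begin{proposition}
\label{prop:cobordism}
Let $M$ be an integral closed oriented manifold of dimension $d \geq 1$. Then there exists an oriented variety $Z$ of dimension $d$ such that $2[M]=2[Z(\Rr)]$.
\end{proposition}
\begin{proof}
By (\ref{p:Omega}.i) we may assume that $d=4n$, and it will suffice to prove that the image of $[M]$ vanishes in the quotient of $\Omega_d$ by $\Lambda \cap \Omega_d$ and the torsion subgroup. This may be checked after localising at each prime, and by \rref{lemm:odd} only the prime two needs to be considered.

The polynomials $\kappa(y_i)$ have integer coefficients by \rref{prop:integral}. For $k \geq 1$, set $y'_k=y_{2k}$ if $k$ is a power of two (including $k=1$), and $y'_k=y_k$ otherwise. This is an enumeration of the elements $y_i$ for $i \geq 2$. By \rref{lemm:y}, the reduction of $h(y'_k)$ modulo $2$ is the sum of $b_k$ or $b_k^2$ and of a polynomial in $b_1,\dots,b_{k-1}$. Thus the polynomials $h(y_i)$ for $i \geq 2$ are algebraically independent over $\Ff_2$. Considering the components of highest weight, we deduce that so are the polynomials $\kappa(y_i)$ for $i \geq 2$.

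Now $\kappa(y_1) \equiv 1 \pmod 2$, and a monomial $y_1^{\alpha_1}y_2^{\alpha_2}\cdots$ of dimension $d$ is determined by the exponents $\alpha_i$ for $i \geq 2$. Therefore the images under $\kappa$ of these monomials are linearly independent modulo $2$. By (\ref{p:Omega}.i) these monomials form a basis of $\Omega_d \otimes \Qq$. Since $\kappa(M)$ has integer coefficients, the coordinates of $[M]$ in this basis lie in $\Zz_{(2)}$, as required.
\end{proof}

\section{Algebraic models}
\label{sect:models}

\subsection{Varieties containing a given divisor}

\begin{para}
\label{p:AK}
We will use the following case of the relative Tognoli theorem of Akbulut--King \cite[Theorem~2.8.4]{AK}. Let $K \subset \Rr^a$ be a compact nonsingular real algebraic set, and $N \subset \Rr^a \times \Rr \times \Rr^{a'}$ a closed manifold, in which $K \times (-\varepsilon,\varepsilon) \times 0$ is an open subset. Let $f \colon N \to \Rr\Pp^m$ be a smooth map whose restriction to $K$ is regular. Then there exist an integer $b$, a nonsingular real algebraic set $V \subset \Rr^b$ containing $K \times 0$, and a diffeomorphism $V \simeq N$ which is the identity on $K$, under which $f$ becomes homotopic to a regular map. (The theorem requires the unoriented bordism class of $f$ to be algebraic, which is automatic for the target $\Rr\Pp^m$.)
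\end{para}

This statement only concerns real points. A projective closure of $V$ is in general singular at some complex points of the closure of $K$, and resolving these singularities would modify the latter. The next proposition avoids this by using a dilatation, in the manner of N\'eron's smoothening process \cite[Chapter~3]{BLR}.

\begin{proposition}
\label{prop:relative}
Let $Z$ be a variety of dimension $d \geq 1$, each of whose components has a real point, and $L$ a line bundle on $Z$. Let $N$ be a closed connected manifold containing $Z(\Rr)$ as a hypersurface with trivial normal bundle, and $\lambda$ a real line bundle on $N$ extending $L(\Rr)$. Then there exist a connected variety $Y$ containing $Z$ as a closed subscheme, a line bundle $H$ on $Y$, and a diffeomorphism $Y(\Rr) \simeq N$ which is the identity on $Z(\Rr)$, under which $H(\Rr) \simeq \lambda$.
\end{proposition}
\begin{proof}
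Using a Veronese embedding, we may assume that $Z \subset \Pp^a$ and $Z(\Rr) \subset \Rr^a$. After twisting by an even power of an ample bundle $L$ is globally generated, so that $L(\Rr)$ is classified by a regular map. We extend it to a map $N \to \Rr\Pp^m$ classifying $\lambda$, embed $N$ as in \rref{p:AK}, and obtain $V \subset \Rr^b$. The Zariski closure $\overline{V} \subset \Pp^b$ is integral, is smooth along $V$, and contains $Z$. Since every closed subscheme disjoint from $V$ is contained in a hypersurface disjoint from $V$ (take a sum of squares of equations), we find a smooth affine open subscheme $U_0 \subset \overline{V} \cap \Ab^b$ containing $V$, and a line bundle $H$ on $U_0$ inducing $\lambda$. We have $U_0(\Rr)=V$.

Let $t$ be the canonical section of $\Oc_{U_0}(Z)$. This line bundle is topologically trivial on $Z(\Rr)$, hence by \rref{p:Weierstrass} has a section $t'$ without zero on $Z(\Rr)$. Let $U_1 \subset U_0$ be the complement of the common zeroes of $t$ and $t'$, and $Y_1 \subset \overline{V} \times \Pp^1$ the closure of the graph of $[t:t'] \colon U_1 \to \Pp^1$. Then $Y_1$ contains $Z = Z \times \{0\}$, and $t$ extends to a section of a line bundle $F$ on $Y_1$. Choose a line bundle $A$ on $Y_1$ and a section $g$ of $A$ such that $U=\{g \neq 0\}$ satisfies $V \subset U \subset U_1$. The ideal $\Ic$ of $Z$ in $Y_1$ is generated by $t$ over $U$, hence for $j$ large we have locally
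\begin{equation}
\label{eq:g_I}
g^j\Ic \subset t\Oc_{Y_1}.
\end{equation}

We now let $Y_2$ be the closure of the graph of the section $t/g^j$ of $F \otimes A^{-j}$ over $U$, in the projective completion of this line bundle over $Y_1$. Then $Y_2 \to Y_1$ is an isomorphism over $U$. We claim that the zero-section intersects $Y_2$ in a subscheme mapping isomorphically onto $Z$. Indeed let $\Spec R \subset Y_1$ be an open subscheme over which $F$ and $A$ are trivial, and $I \subset R$ the ideal of $Z$. The corresponding affine chart of $Y_2$ is the spectrum of $R'=R[\theta] \subset R[g^{-1}]$, where $\theta=t/g^j$. By \eqref{eq:g_I} we have $I \subset \theta R'$, whence a surjection
\[
R/I \to R'/\theta R'.
\]
It becomes bijective after inverting $g$. But $g$ is a nonzerodivisor in $R/I$, because each component of $Z$ meets $V$. This proves the claim.

Thus $Z$ is a smooth effective Cartier divisor in $Y_2$, hence $Y_2$ is smooth along $Z$. Let $Y \to Y_2$ be a projective resolution of singularities which is an isomorphism over the smooth locus. Then $Y$ contains $Z$ and $U$, and $H|_U$ extends to $Y$. Finally $V=U(\Rr)$ is compact and dense in the manifold $Y(\Rr)$, so that $Y(\Rr)=V$.
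\end{proof}

\subsection{The residual hypersurface}

\begin{proposition}
\label{prop:residual}
Let $Y$ be a connected variety of dimension $d+1 \geq 2$, and $Z \subset Y$ a smooth divisor having a real point, with an orientation $(L,\rho)$. Assume that:
\begin{enumerate}[(i)]
\item there is a line bundle $H$ on $Y$ such that $H(\Rr)|_{Z(\Rr)} \simeq L(\Rr)$,
\item there is a smooth section $u$ of $\omega_Y(\Rr)$ transverse to the zero-section, whose zero-locus is a disjoint union $M \sqcup Z(\Rr)$, and which induces the given orientation of $Z(\Rr)$.
\end{enumerate}
Then $M$, with the orientation induced by $u$, is diffeomorphic to the real locus of a geometrically connected oriented variety.
\end{proposition}
\begin{proof}
\emph{Step 1: choice of sections.} Consider the line bundle
\[
D=\omega_Y(Z) \otimes H^2.
\]
The residue map and $\rho$ identify $D|_Z$ with $(L \otimes H|_Z)^2$. The real line bundle induced by $L \otimes H|_Z$ is trivial. Twisting $H$ by a large even power of a very ample bundle, we may therefore assume by \rref{p:Weierstrass} that $L \otimes H|_Z$ is very ample, and has a section $e$ without real zero. We may also assume that $D(-2Z)$ is very ample, and that
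\begin{equation}
\label{eq:vanishing}
H^1(Y,D(-2Z))=0 \quad \text{and} \quad H^1(Z,L \otimes H(-Z)|_Z)=0.
\end{equation}
Perturbing $e$, we arrange that its zero-locus $E \subset Z$ be smooth.

Let $\Ic_E$ be the ideal of $E$ in $Y$, and $z$ the canonical section of $\Oc(Z)$. We have exact sequences
\[
0 \to D(-2Z) \xrightarrow{z} \Ic_E \otimes D(-Z) \to L \otimes H(-Z)|_Z \to 0,
\]
\[
0 \to \Ic_E \otimes D(-Z) \xrightarrow{z} \Ic_E^2 \otimes D \to D|_Z(-2E) \to 0.
\]
It thus follows from \eqref{eq:vanishing} that there exists
\[
s_0 \in H^0(Y,\Ic_E^2 \otimes D) \quad \text{such that $s_0|_Z=e^2$.}
\]

\emph{Step 2: contraction of $Z$.} Let $\pi \colon Y' \to Y$ be the blow-up of $E$, with exceptional divisor $\Ec$, and let $Z' \simeq Z$ be the strict transform of $Z$. We have $Y'(\Rr)=Y(\Rr)$. As $E$ has codimension two, we have $\omega_{Y'}(Z')=\pi^*(\omega_Y(Z))$. Setting $G=(\pi^*H)(-\Ec)$ and $F=(\pi^*D)(-2\Ec)$, we obtain
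\begin{equation}
\label{eq:F}
F = \omega_{Y'}(Z') \otimes G^2.
\end{equation}
Let $w_1,\dots,w_c$ be a basis of $H^0(Y,D(-2Z))$. The sections $s_0,z^2w_1,\dots,z^2w_c$ of $\Ic_E^2 \otimes D$ induce sections of $F$. The set of common zeroes of the last $c$ of them is $Z'$, and the first one has no zero on $Z'$, since $s_0|_Z$ has divisor $2E$. They thus define a morphism
\[
\varphi \colon Y' \to \Pp^c \quad \text{such that $\varphi^*\Oc(1)=F$.}
\]
The preimage of the point $o=[1:0:\dots:0]$ is the set $Z'$, and $\varphi$ restricts to a locally closed immersion on $Y \smallsetminus Z$, because $D(-2Z)$ is very ample. In particular $\varphi$ identifies $Y(\Rr) \smallsetminus Z(\Rr)$ with a properly embedded submanifold of $\Rr\Pp^c \smallsetminus \{o\}$.\\

\emph{Step 3: construction of $X$.} Fix a positive trivialisation of $G^2(\Rr)$. By \eqref{eq:F} we may view the sections of $F(\Rr)$ as top degree forms on $Y(\Rr)$ with at most a simple pole along $Z(\Rr)$. If $t$ is a local equation of $Z(\Rr)$, then $s_0=t^{-1}dt \wedge \alpha$, where $\alpha$ is positive on $Z(\Rr)$ because $s_0|_Z=e^2$. By (ii), the forms $s_0$ and $u$ therefore have the same sign on the complement of $Z(\Rr)$ in some neighbourhood of $Z(\Rr)$, which we may take disjoint from $M$. Let $\chi \colon Y(\Rr) \to [0,1]$ be a smooth function supported in that neighbourhood, and equal to $1$ near $Z(\Rr)$. Then
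\[
v=\chi s_0+(1-\chi)u
\]
is a smooth section of $F(\Rr)$ whose zero-locus is $M$, and which coincides with $u$ near $M$.

The section $v-s_0$ has compact support in $Y(\Rr) \smallsetminus Z(\Rr)$. By Step~2 it follows that $v$ is the pullback along $\varphi$ of a smooth section of $\Oc(1)(\Rr)$ over $\Rr\Pp^c$. By \rref{p:Weierstrass} we may approximate the latter by $f/q^k$, where $q$ is the sum of the squares of the coordinates, and $f$ a real form of degree $2k+1$. We let $X \subset Y'$ be the zero-locus of $\varphi^*f$. Since $f(o) \neq 0$, we have $X \cap Z'=\varnothing$. Perturbing $f$, we may assume by Bertini's theorem that $X$ is smooth and geometrically connected. By \rref{p:induced}, the manifold $X(\Rr)$ with the orientation induced by $\varphi^*f$ is diffeomorphic to $M$.\\

\emph{Step 4: the orientation of $X$.} The canonical section of $\Oc(Z')$ has no zero on $X$. So by \eqref{eq:F} the adjunction formula yields
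\begin{equation}
\label{eq:adjunction}
\omega_X \simeq (\omega_{Y'} \otimes F^{2k+1})|_X \simeq (\omega_{Y'} \otimes G \otimes F^k)^2|_X,
\end{equation}
which is an orientation of $X$. At a point of $X(\Rr)$, let us write $\varphi^*f=(t\,dt \wedge \alpha) \otimes l^2$, where $t$ is a real local equation of $X$, and $l$ a real local generator of $G \otimes F^k$. Then \eqref{eq:adjunction} maps $\alpha|_X$ to the square of $(dt \wedge \alpha) \otimes l$. Therefore the orientation of $X(\Rr)$ given by \rref{p:Lambda} is the one induced by $\varphi^*f$, which concludes the proof.
\end{proof}

\subsection{The main theorem}

\begin{theorem}
\label{th:cobordism_invariance}
Let $M$ be a closed oriented manifold and $Z$ an oriented variety, both of dimension $d \geq 1$, such that $2[M]=2[Z(\Rr)]$ in $\Omega$. Then $M$ is diffeomorphic, as an oriented manifold, to the real locus of a geometrically connected oriented variety.
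\end{theorem}
\begin{proof}
We discard the components of $Z$ without real points. Adding a copy of $(\Pp^1)^d$, whose real locus bounds, we may assume that $Z \neq \varnothing$. Let $(L,\rho)$ be the orientation of $Z$. By (\ref{p:Omega}.iii), the equality $2[M]=2[Z(\Rr)]$ also holds in the oriented bordism group of $\Rr\Pp^\infty$, where $M$ is equipped with the trivial line bundle and $Z(\Rr)$ with $L(\Rr)$. We thus find a compact oriented manifold $W$ with
\[
\partial W = (-Z(\Rr)) \sqcup (-Z(\Rr)) \sqcup M \sqcup M,
\]
together with a line bundle extending the given ones. Taking interior connected sums, we may assume that $W$ is connected.

Let $N$ be the closed manifold obtained from $W$ by identifying the two copies of $M$, and the two copies of $Z(\Rr)$. It contains $M$ and $Z(\Rr)$ as disjoint hypersurfaces with trivial normal bundles, and carries a line bundle $\lambda$ extending $L(\Rr)$. The orientation of $W$ is reversed upon crossing either hypersurface. There is therefore a section $u$ of $\det T^*N$ which is positive on the interior of $W$, and vanishes transversally along $M \sqcup Z(\Rr)$. The orientation induced by $u$ is opposite to the boundary orientation, hence is the given one on $Z(\Rr)$ and the opposite one on $M$.

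Applying \rref{prop:relative} and then \rref{prop:residual}, we obtain a geometrically connected variety with an orientation $(L',\rho')$, whose real locus is $-M$. It remains to replace $\rho'$ with $-\rho'$.
\end{proof}

\begin{theorem}
\label{th:main}
The real locus of an oriented variety is integral. Conversely, every integral closed oriented manifold of positive dimension is diffeomorphic, as an oriented manifold, to the real locus of a geometrically connected oriented variety.
\end{theorem}
\begin{proof}
The first statement is \rref{prop:integral}. The second follows by combining \rref{prop:cobordism} with \rref{th:cobordism_invariance}.
\end{proof}

\begin{para}
\label{p:cor}
Let us deduce Corollary~\ref{intro:cor}. When $M$ is spin, the numbers $\Ah_f(M)$ are indices of twisted Dirac operators, which together with \rref{p:numbers} gives (i). In dimension four the numbers $\Ah_f(M)$ are the integral linear combinations of the first Pontryagin number and of the $\Ah$-genus, and the latter is $-1/8$ times the signature. This gives (ii).

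If $M$ is integral of dimension $d \equiv 4 \pmod 8$, then all the numbers $\Ah_f(M \sqcup M)$ are even. By Stong's theorem \cite{Stong-II} this implies that $M \sqcup M$ has the same Pontryagin numbers as a closed spin manifold, whose signature is divisible by $16$ by Ochanine's theorem \cite{Ochanine}. This gives (iii). Finally the $\Ah$-genus of $\Cc\Pp^{2n}$ is $(-1)^n2^{-4n}\binom{2n}{n}$, which is not an integer when $n \geq 1$, whence (iv).
\end{para}

\end{document}
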